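\documentclass[a4paper,11pt]{article}
\usepackage[margin=2.3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{problem}[theorem]{Problem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\kk}{\mathsf{k}}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\med}{med}
\DeclareMathOperator{\dist}{dist}
\newcommand{\head}[1]{\medskip\noindent\textbf{#1 --}}

\begin{document}

\title{Embedding finite metric spaces with distortion two\\ in sublinear dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the least dimension $\kk_n^\alpha$ such that every $n$-point metric space embeds with distortion $\alpha$ into some normed space of that dimension. For every fixed $\alpha<2$ it is known to be linear in $n$. We show that this fails at the critical value itself: every $n$-point metric space embeds with distortion $2$ into a normed space of dimension $n^{2/3}(\log n)^{O(1)}$, whatever its aspect ratio. Hence $\kk_n^\alpha=o(n)$ if and only if $\alpha\geq 2$. At distortion $2$ there is no room for approximation errors. We deal with this by combining exact least-norm interpolation by random features with a choice of features that vanish where the Lipschitz condition is tight.
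\end{abstract}

\section{Introduction}

How many dimensions does a normed space need in order to contain a given $n$-point metric space $(X,d)$ up to a factor $\alpha$, if the norm may depend on $X$? The question goes back to Johnson and Lindenstrauss \cite{JL84}. Following \cite{Nao18}, we write $\kk_n^\alpha$ for the least $k$ such that every $n$-point metric space admits a map $\Phi$ into some normed space of dimension at most $k$ with
\[
 d(x,y)/\alpha\leq\|\Phi(x)-\Phi(y)\|\leq d(x,y)\qquad(x,y\in X).
\]
The Fr\'echet embedding gives $\kk_n^1\leq n-1$. Arias-de-Reyna and Rodr\'iguez-Piazza \cite{AR92} proved that $\kk_n^\alpha\geq c(\alpha)n$ for every $\alpha<2$, and Matou\v{s}ek \cite{Mat96} proved that $\kk_n^3=O(\sqrt n\log n)$. These results leave the following problem open.

\begin{problem}[The threshold for sublinear dimension]\label{prob}
For which $\alpha$ is $\kk_n^\alpha=o(n)$? In particular, is $\kk_n^2=o(n)$?
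\end{problem}

We answer both questions. The following theorem is proved in Section~\ref{sec:proof}.

\begin{theorem}[Distortion two]\label{thm:main}
There is a universal constant $C$ such that $\kk_n^2\leq Cn^{2/3}(\log n)^{17}$ for all $n\geq2$.
\end{theorem}

Together with \cite{AR92}, this gives:

\begin{corollary}
For fixed $\alpha\geq1$, we have $\kk_n^\alpha=o(n)$ if and only if $\alpha\geq2$.
\end{corollary}

\head{On the exponent}
We do not determine the order of $\kk_n^2$. The best lower bound we know is of order $\sqrt n$ \cite{Mat96}, and we do not claim that the exponent $2/3$ is optimal. We have not tried to reduce the power of the logarithm.

\subsection{Motivation and related literature}

Metric dimension reduction asks whether $\log n$ can play, for an $n$-point metric space, the role that dimension plays for a normed space. We refer to \cite{Nao18} and \cite[Chapter~15]{Mat02} for background.

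\head{Lower bounds}
Bourgain \cite{Bou85} showed that $O(\log n)$ dimensions do not suffice for constant distortion. Matou\v{s}ek \cite{Mat96} extended the method of \cite{AR92} and obtained $\kk_n^\alpha\geq c(\alpha)n^{1/(2\alpha)}$ for all $\alpha$, with the better exponent $1/2$ for $\alpha<3$. A spectral approach to polynomial lower bounds is due to Naor \cite{Nao17}. Superlogarithmic distortions are treated in \cite{AT25}.

\head{Upper bounds}
Johnson, Lindenstrauss and Schechtman \cite{JLS87} obtained dimension $n^{O(1/\alpha)}$. Matou\v{s}ek \cite{Mat96} improved this to $O(\ell n^{1/\ell}\log n)$ for distortion $2\ell-1$, using the $\ell_\infty$ norm. He also showed that a single normed space hosting all $n$-point metrics with a fixed distortion $\alpha<3$ must have dimension linear in $n$. The norm in Theorem~\ref{thm:main} therefore has to depend on the metric.

\head{Earlier ideas used in the proof}
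Passing through a Hilbert space and projecting at random is the approach of \cite{JL84,JLS87}. We use random landmarks as in the distance oracles of Thorup and Zwick \cite{TZ05}, the ball-growing partitions of \cite{AP90,LS93}, and the standard contraction of short distances to remove the aspect ratio. Lemma~\ref{lem:interp} solves linear constraints exactly by inverting a well-conditioned random Gram matrix, and then bounds the effect of the solution elsewhere. This technique is used for dual certificates in \cite{CR13}, whose Gaussian argument we follow, and for ellipsoid fitting in \cite{BMMP23}. The new ingredient is the construction of Sections~\ref{sec:base}--\ref{sec:end}, which places all random errors where the Lipschitz condition can absorb them.

\subsection{The dual formulation}

We never describe the norm directly. We construct a space of functions on $X$ instead.

\begin{lemma}[Dual problem]\label{lem:dual}
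Let $E\subseteq\R^X$ be a linear space. Suppose that for all distinct $u,v\in X$ there is a $1$-Lipschitz $f\in E$ with $|f(u)-f(v)|\geq d(u,v)/2$. Then $X$ embeds with distortion $2$ into a normed space of dimension at most $\dim E$.
\end{lemma}

\begin{proof}
Fix $x_0\in X$. The Lipschitz constant is a norm on $E'=\{f-f(x_0):f\in E\}$. Let $\Phi(x)$ be evaluation at $x$, an element of the dual of $E'$. Then $\|\Phi(u)-\Phi(v)\|$ is the maximum of $|f(u)-f(v)|$ over $1$-Lipschitz $f\in E$, which lies between $d(u,v)/2$ and $d(u,v)$.
\end{proof}

We say that a function $f$ as in Lemma~\ref{lem:dual} \emph{serves} the pair $\{u,v\}$.

\section{Proof of Theorem~\ref{thm:main}}\label{sec:proof}

\noindent\textbf{Notation --}
The letter $C$ denotes universal constants, which may differ between occurrences. Balls $B(x,r)$ are closed, $t_+=\max(t,0)$, and $\med$ is the median of three numbers. The pointwise median of three $1$-Lipschitz functions is $1$-Lipschitz. A function is \emph{$s$-sparse} if it is nonzero at no more than $s$ points. We fix
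\[
 L=\lfloor\log_2(n+1)\rfloor+1,\qquad \eps=2^{-20}L^{-2},\qquad m=\lceil n^{2/3}\rceil,\qquad s=\lceil n^{1/3}\rceil .
\]

\subsection{Least-norm interpolation of sparse functions}

In this subsection $Y$ is any pseudometric space with at most $n+1$ points. For $\varphi:Y\to\ell_2$ and $f:Y\to\R$, set
\[
 \|f\|_\varphi=\min\{\|\psi\|_2: f-\langle\psi,\varphi(\cdot)\rangle\text{ is constant}\},
\]
with $\min\emptyset=\infty$. The next two lemmas are proved in Sections~\ref{sec:features} and~\ref{sec:interp}.

\begin{lemma}[A feature map]\label{lem:features}
There is a $1$-Lipschitz map $\varphi:Y\to\ell_2$ with the following properties.
\begin{itemize}
\item[$(i)$] Every $r$-sparse Lipschitz function $f$ satisfies $\|f\|_\varphi\leq C\sqrt r\,L^4\Lip(f)$.
\item[$(ii)$] For every nonempty $Z\subseteq Y$ and $R>0$ there is $\chi:Y\to[0,1]$ that equals $1$ on $Z$, vanishes at distance more than $R$ from $Z$, and satisfies $\Lip(\chi)\leq32L^2/R$ and $\|\chi\|_\varphi\leq C\sqrt{|Z|}\,L^3/R$.
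\end{itemize}
\end{lemma}

\begin{lemma}[Least-norm interpolation]\label{lem:interp}
Let $\varphi:Y\to\ell_2$ be $1$-Lipschitz. Consider at most $n^2$ functions $f_i$ with $\|f_i\|_\varphi<\infty$, and nonempty sets $W_i\subseteq Y$ of size at most $w$. For every integer $D\geq100(w+L)$ there is a linear space of dimension at most $D+1$ containing functions $\tilde f_i$ such that
\[
 \tilde f_i=f_i\ \text{ on }W_i,\qquad \Lip(\tilde f_i-f_i)\leq8\sqrt{L/D}\,\|f_i\|_\varphi .
\]
\end{lemma}

Combining the two gives:

\begin{corollary}[Sparse functions]\label{cor:sparse}
Let $r\geq1$ and $\theta\in(0,1]$. Consider at most $n^2$ functions $f_i$ that are $r$-sparse and $2$-Lipschitz, and nonempty sets $W_i$ of size at most $r+1$. There is a linear space of dimension at most $CrL^9/\theta^2$ containing functions $\tilde f_i$ with $\tilde f_i=f_i$ on $W_i$ and $\Lip(\tilde f_i-f_i)\leq\theta$.
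\end{corollary}

\subsection{Reducing to critical pairs}

Call a set $\{x\in X:d(z,x)\in I\}$, with $z\in X$ and $I$ an interval, a \emph{shell}. There are at most $n^3$ nonempty shells. By a union bound, a sample of $\lceil3(n/r)\ln n\rceil$ independent uniform points meets every shell of size greater than $r$ with positive probability. We can therefore fix two sets of landmarks $A,A'\subseteq X$ with
\[
 |A|\leq Cn^{1/3}L,\qquad |A'|\leq Cn^{2/3}L,
\]
such that a shell missing $A$ has at most $m$ points, and a shell missing $A'$ has at most $s$ points.

Label each pair $\{u,v\}$ so that $d(u,A)\leq d(v,A)$, and set
\[
 \rho=d(u,v)/4,\qquad \delta=d(u,A)-\rho .
\]

\head{Pairs close to a landmark}
If some $z\in A\cup A'$ is within distance $\rho$ of $u$ or $v$, then $d(z,\cdot)$ serves the pair. For all other pairs we have $\delta>0$, and for $z\in\{u,v\}$,
\begin{equation}\label{eq:balls}
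 |B(z,\rho)|\leq s,\qquad |\{x:d(z,x)<\rho+\delta\}|\leq m .
\end{equation}

\head{Pairs with room to spare}
Suppose next that $\delta\geq\eps\rho/10$, and let $R=(1+\eps/10)\rho$. The function
\[
 f=\med\big(R-d(u,\cdot),\,0,\,d(v,\cdot)-R\big)
\]
is $1$-Lipschitz, is $2m$-sparse by \eqref{eq:balls}, and has $f(u)-f(v)=2R$. Apply Corollary~\ref{cor:sparse} to all these pairs, with $W=\{u,v\}$ and $\theta=\eps/10$. We obtain a space $E_1$ with $\dim E_1\leq CmL^{13}$, and $\tilde f/(1+\eps/10)\in E_1$ serves $\{u,v\}$.

\head{Critical pairs}
The remaining pairs, which we call \emph{critical}, satisfy \eqref{eq:balls} and
\begin{equation}\label{eq:critical}
 0<\delta<\eps\rho/10 .
\end{equation}
Here $\delta/\rho$ can be arbitrarily small, and the previous argument would require an unaffordable precision. Put
\[
 U=\rho-d(u,\cdot),\qquad V=d(v,\cdot)-\rho .
\]
Then $U\leq V$, $U(u)=\rho$ and $V(v)=-\rho$, so every $1$-Lipschitz function between $U$ and $V$ serves the pair. We first build a base function $F$ that lies between $U$ and $V$ outside $B(u,\rho)\cup B(v,\rho)$. We then correct it on these two small balls. The base function has a margin at a point only when the distance from that point to a landmark avoids certain thin bands. The correction will use features that vanish on those bands.

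\subsection{The base function}\label{sec:base}

\head{Bands}
Let $q=1+\eps$ and $J=\lceil\log_q(4/\eps)\rceil\leq CL^3$. For $0\leq i<J$, define
\[
 \cB_i=\bigcup_{k\in\mathbb Z,\ k\equiv i\ (\mathrm{mod}\ J)}[q^k,q^{k+3}],\qquad \lambda_i(t)=|\cB_i\cap[0,t]| .
\]
We call the intervals in this union \emph{bands}. Summing a geometric series gives $\lambda_i(t)\leq5\eps t$. Let $E_0$ be the span of the constants and of the functions
\[
 d(z,\cdot),\qquad \big(d(c,\cdot)-d(c,c')\big)_+,\qquad \lambda_i(d(c,\cdot)),
\]
for $z\in A\cup A'$, $c,c'\in A$ and $0\leq i<J$. Then $\dim E_0\leq Cn^{2/3}L^4$.

Fix a critical pair. Choose $c\in A$ with $d(u,c)=\rho+\delta$, and let $i$ be the residue modulo $J$ of the integer $k$ with $q^{k+1}\leq2\rho<q^{k+2}$. We call $(c,i)$ the \emph{class} of the pair. Write the \emph{central band} $[q^k,q^{k+3}]$ as $[2\rho-a_-,2\rho+a_+]$. The choices of $k$ and $J$ give
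\begin{equation}\label{eq:bands}
 a_-,a_+\geq\eps\rho,\qquad\text{and all other bands of $\cB_i$ lie in }[0,\eps\rho]\cup[14\rho,\infty).
\end{equation}
Define functions on $X$ by
\[
 g=d(c,\cdot),\qquad h=2\rho-g,\qquad H=\lambda_i(2\rho)-\lambda_i(g),\qquad b=\dist(g,\cB_i).
\]
Since $g(u)=\rho+\delta$ and $|g(v)-4\rho|\leq\rho+\delta$, the triangle inequality gives
\begin{equation}\label{eq:UV}
 U\leq h+\delta,\qquad -V\leq-h+\delta .
\end{equation}
The function $b$ is $1$-Lipschitz, so
\[
 d'(x,y)=\min\{d(x,y),\,b(x)+b(y)\},\qquad d'(x,*)=b(x)
\]
defines a pseudometric on $X\cup\{*\}$, where $*$ is an extra point. Both $b$ and $d'$ depend only on the class.

\head{Flattening the middle}
We want the base function to be flat where $|h|\leq2\delta$. This amounts to subtracting $\kappa(g)$, where
\[
 \kappa(t)=\med(-2\delta,\,2\rho-t,\,2\delta).
\]
The function $\kappa(g)$ need not belong to $E_0$. Let $\tilde\kappa$ be the piecewise linear interpolant of $\kappa$ at the knots $\{d(c,c'):c'\in A\}$, extended as a constant after the last knot. As $0$ is a knot, $\tilde\kappa(g)\in E_0$. The function $\tilde\kappa$ is nonincreasing and $1$-Lipschitz, and $|\tilde\kappa|\leq2\delta$.

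Call $x$ \emph{exceptional} if $\tilde\kappa(g(x))\neq\kappa(g(x))$. In that case $g(x)$ lies in one of the at most two open gaps of the knot set (possibly the unbounded one) that contain $2\rho\pm2\delta$. Each gap defines a shell missing $A$. So there are at most $2m$ exceptional points.

\head{Plateaus}
For $z\in\{u,v\}$, let
\[
 Z_z=\{x:d(z,x)<\rho+\delta\}\cup\{x\in B(z,3\rho/2):x\text{ is exceptional}\}.
\]
Then $|Z_z|\leq3m$. Let $\chi_z$ be given by Lemma~\ref{lem:features}$(ii)$ for $Y=X$, $Z=Z_z$ and $R=\rho/4$. It vanishes outside $B(z,7\rho/4)$. The function $\chi=\chi_u-\chi_v$ satisfies $\Lip(\chi)\leq256L^2/\rho$ and $\|\chi\|_\varphi\leq C\sqrt m\,L^3/\rho$. Apply Lemma~\ref{lem:interp} to all critical pairs, with $W=\{u,v\}$. We obtain a space $E_2$ with $\dim E_2\leq CmL^7$, containing for each critical pair a function $\tilde\chi$ such that
\begin{equation}\label{eq:chi}
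 \tilde\chi=\chi\ \text{ on }\{u,v\},\qquad \Lip(\tilde\chi-\chi)\leq\frac1{48\rho}.
\end{equation}

We can now define the base function:
\begin{equation}\label{eq:F}
 F=(1-\sigma)\big(H-\tilde\kappa(g)\big)+8\delta\tilde\chi\ \in E_0+E_2,\qquad \sigma=2^{12}L^2\delta/\rho .
\end{equation}
By \eqref{eq:critical}, $\sigma\leq1/2$. The two lemmas below, proved in Sections~\ref{sec:slack} and~\ref{sec:envelope}, quantify the margins of $F$.

\begin{lemma}[Margin in the Lipschitz condition]\label{lem:slack}
For all $x,y\in X$, we have $|F(x)-F(y)|\leq d(x,y)-\frac14d'(x,y)$.
\end{lemma}

\begin{lemma}[Position relative to $U$ and $V$]\label{lem:envelope}
Let $\eta=\eps/14$.
\begin{itemize}
\item[$(i)$] $F-U\geq\eta b$ outside $B(u,\rho)$, and $U-F\leq b$ on $B(u,\rho)$.
\item[$(ii)$] $V-F\geq\eta b$ outside $B(v,\rho)$, and $F-V\leq b$ on $B(v,\rho)$.
\end{itemize}
\end{lemma}

\subsection{Ending the proof}\label{sec:end}

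For each critical pair, let
\[
 e=\med(U,F,V)-F=(U-F)_+-(F-V)_+,\qquad W=B(u,\rho)\cup B(v,\rho).
\]
By Lemma~\ref{lem:envelope}, $e$ vanishes outside $W$ and $|e|\leq b$. By \eqref{eq:balls}, it is $2s$-sparse. By Lemma~\ref{lem:slack}, it is $2$-Lipschitz for $d$. Setting $e(*)=0$, we deduce that $e$ is $2$-Lipschitz for $d'$ on $X\cup\{*\}$.

Fix a class $(c,i)$. Apply Corollary~\ref{cor:sparse} in the space $(X\cup\{*\},d')$ to all critical pairs of this class, with interpolation sets $W\cup\{*\}$ and $\theta=\eta$. After restricting to $X$, we obtain a space $E_{c,i}$ with $\dim E_{c,i}\leq CsL^{13}$. For each of these pairs it contains a function $\tilde e$ whose error $\xi=\tilde e-e$ satisfies
\begin{equation}\label{eq:xi}
 \xi=0\ \text{ on }W,\qquad |\xi(x)-\xi(y)|\leq\eta\,d'(x,y),\qquad |\xi|\leq\eta b .
\end{equation}
The last inequality comes from exact interpolation at $*$.

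We claim that $f=F+\tilde e$ serves $\{u,v\}$. By Lemma~\ref{lem:slack} and \eqref{eq:xi}, the function $F+\xi$ is $1$-Lipschitz for $d$. On $W$ we have $\xi=0$ and $f=\med(U,F,V)$. Outside $W$ we have $f=F+\xi$, and this lies between $U$ and $V$ by Lemma~\ref{lem:envelope} and \eqref{eq:xi}. Therefore
\[
 f=\med(U,F+\xi,V)\qquad\text{on all of }X .
\]
So $f$ is $1$-Lipschitz and lies between $U$ and $V$, which proves the claim.

Every pair is thus served by a function in $E=E_0+E_1+E_2+\sum_{c,i}E_{c,i}$, and
\[
 \dim E\leq Cn^{2/3}L^{13}+|A|\cdot J\cdot CsL^{13}\leq Cn^{2/3}L^{17}.
\]
Theorem~\ref{thm:main} follows from Lemma~\ref{lem:dual}.\qed

\section{Auxiliary proofs}

\subsection{Proof of Lemma~\ref{lem:features}}\label{sec:features}

After identifying points at distance zero, we may assume that $(Y,d)$ is a metric space. Note that $|Y|<2^L$.

\head{Contracting short distances}
For $j\in\mathbb Z$, let $d_j$ be the shortest-path pseudometric obtained from $d$ by giving length zero to all pairs with $d(x,y)\leq2^{j-L}$. A simple path has fewer than $2^L$ edges, so $d-2^j\leq d_j\leq d$. We call the classes of the relation $d_j=0$ the \emph{$j$-clusters}. Each $j$-cluster is contained in a $(j+1)$-cluster.

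\head{Partitions}
Let $t=2^j$. We claim that $Y$ has a partition $\cP_j$ into sets of $d_j$-diameter at most $4(L-1)t$, such that each point is at $d_j$-distance less than $t$ from at most $L$ parts.

We proceed in rounds, taking all balls for $d_j$. At the start of a round, let $Y'$ be the set of points not yet assigned to a part. While $Y'$ is nonempty, pick $z\in Y'$ and the least integer $l\geq0$ with
\[
 |Y'\cap B(z,2t(l+1))|\leq2\,|Y'\cap B(z,2tl)| .
\]
Since $|Y|<2^L$, we have $l\leq L-1$. Make $Y'\cap B(z,2tl)$ a part, and remove $B(z,2t(l+1))$ from $Y'$. Each round assigns at least half of the unassigned points, so there are at most $L$ rounds. Two parts of the same round are more than $2t$ apart. The claim follows.

\head{Partitions of unity}
For $P\in\cP_j$, let
\[
 \beta_P=\big(1-2^{-j}d_j(\cdot,P)\big)_+,\qquad w_P=\beta_P\Big/\sum_{P'\in\cP_j}\beta_{P'},\qquad S_P=\{w_P>0\}.
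\]
The denominator is at least $1$. Each $w_P$ is constant on $j$-clusters, each $S_P$ has $d$-diameter at most $4L2^j$, and each point lies in at most $L$ of the sets $S_P$, $P\in\cP_j$. Moreover,
\begin{equation}\label{eq:w}
 \sum_{P\in\cP_j}|w_P(x)-w_P(y)|\leq2\sum_{P\in\cP_j}|\beta_P(x)-\beta_P(y)|\leq4L\,2^{-j}d(x,y).
\end{equation}

The \emph{features of level $j$} are the functions $2^jw_P$ and $2^jw_Pw_Q$, for $P\in\cP_j$ and $Q\in\cP_{j+1}$. Let $x,y$ be at distance $r>0$. By \eqref{eq:w}, the increments between $x$ and $y$ of the features of level $j$ have $\ell_1$ norm at most $\min(2^{j+2},10Lr)$. They vanish if $2^{j-L}\geq r$. The sum of the squared increments over all levels is therefore at most
\[
 \sum_{j:\,2^j\leq r}4^{j+2}+L(10Lr)^2\leq144L^3r^2 .
\]
Fix $y_0\in Y$, and let $\varphi(x)$ have coordinates $(\omega(x)-\omega(y_0))/(12L^{3/2})$, where $\omega$ runs over all features. Then $\varphi$ is $1$-Lipschitz. If $f$ is a constant plus a finite combination $\sum_\omega a_\omega\omega$, then $\|f\|_\varphi\leq12L^{3/2}\|a\|_2$.

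\head{Property $(i)$}
By treating positive and negative parts separately, we may assume that $f\geq0$ and $\Lip(f)\leq1$. Let $\mu_P=\min_{S_P}f$ and $f_j=\sum_{P\in\cP_j}\mu_Pw_P$. For $j$ sufficiently negative, all $S_P$ are singletons and $f_j=f$. For $j$ large, $f_j$ is constant. So $f$ is a constant plus a finite sum of the differences
\[
 f_j-f_{j+1}=\sum_{P\in\cP_j,\,Q\in\cP_{j+1}}\frac{\mu_P-\mu_Q}{2^j}\cdot2^jw_Pw_Q .
\]
Consider a nonzero term, so that $S_P\cap S_Q\neq\emptyset$ and $\mu_P\neq\mu_Q$. The diameter bounds show that its coefficient is at most $12L$ in absolute value.

To count these terms, choose a $j$-cluster $K\subseteq S_P\cap S_Q$. One of $\mu_P,\mu_Q$ is positive, so $K$ lies in the support of $f$. Since $S_P\neq S_Q$, one of these two sets contains a point outside $K$. Hence
\[
 2^{j-L}<d(K,Y\setminus K)\leq8L2^j .
\]
A given set $K$ satisfies these inequalities for at most $4L$ values of $j$. The clusters of all levels form a laminar family, so at most $2r$ distinct clusters lie in the support of an $r$-sparse function. Each $(K,j)$ arises from at most $L^2$ pairs $(P,Q)$. There are thus at most $8rL^3$ nonzero terms in total, and
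\[
 \|f\|_\varphi\leq12L^{3/2}\cdot12L\cdot\sqrt{8rL^3}\leq C\sqrt r\,L^4 .
\]

\head{Property $(ii)$}
Choose $j$ with $4L2^j\leq R<8L2^j$. Let $\chi$ be the sum of the $w_P$, $P\in\cP_j$, for which $S_P$ meets $Z$. Then $\chi=1$ on $Z$, and $\chi=0$ at distance more than $R$ from $Z$. The Lipschitz bound follows from \eqref{eq:w}. The sum has at most $L|Z|$ terms, each equal to $2^{-j}$ times a feature. Hence $\|\chi\|_\varphi\leq96L^3\sqrt{|Z|}/R$.\qed

\subsection{Proof of Lemma~\ref{lem:interp}}\label{sec:interp}

Let $\mathcal H$ be the finite-dimensional span of $\varphi(Y)$. Choose $\psi_i\in\mathcal H$ attaining $\|f_i\|_\varphi$. Let $\Gamma:\mathcal H\to\R^D$ be a matrix with independent standard Gaussian entries. Our space consists of the functions $\langle a,\Gamma\varphi(\cdot)\rangle+a_0$, with $a\in\R^D$ and $a_0\in\R$.

Let $T_i$ be the span of $\psi_i$ and of the vectors $\varphi(x)-\varphi(y)$ for $x,y\in W_i$. Then $\dim T_i\leq w$. Let $\Gamma_i$ be the restriction of $\Gamma$ to $T_i$. By \cite[Theorem~II.13]{DS01}, the least singular value of a $D\times k$ standard Gaussian matrix is below $\sqrt D-\sqrt k-t$ with probability at most $e^{-t^2/2}$. Hence $\Gamma_i^\top\Gamma_i\succeq\frac D4\mathrm{Id}$ with probability at least $1-e^{-D/32}$. On this event, set
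\[
 a_i=\Gamma_i(\Gamma_i^\top\Gamma_i)^{-1}\psi_i,\qquad\text{so that}\quad\|a_i\|_2\leq2\|\psi_i\|_2/\sqrt D .
\]
For $z\in\mathcal H$, let $z^\perp$ be its component orthogonal to $T_i$. Since $\Gamma_i^\top a_i=\psi_i\in T_i$, we have
\begin{equation}\label{eq:residual}
 \langle a_i,\Gamma z\rangle-\langle\psi_i,z\rangle=\langle a_i,\Gamma z^\perp\rangle .
\end{equation}
For $z\in T_i$ this is zero. So we can choose the additive constant in $\tilde f_i=\langle a_i,\Gamma\varphi(\cdot)\rangle+\mathrm{const}$ to get $\tilde f_i=f_i$ on $W_i$.

Now take $z=\varphi(x)-\varphi(y)$ for arbitrary $x,y\in Y$. Conditionally on $\Gamma_i$, the right side of \eqref{eq:residual} is a centered Gaussian with standard deviation at most $\|a_i\|_2\,d(x,y)$. Its absolute value exceeds $4\sqrt L\,\|a_i\|_2\,d(x,y)$ with probability at most $2e^{-8L}$. There are at most $4^L$ indices $i$ and at most $16^L$ triples $(i,x,y)$. Since
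\[
 4^Le^{-D/32}+2\cdot16^Le^{-8L}<1,
\]
some $\Gamma$ satisfies all the required bounds.\qed

\subsection{Proof of Lemma~\ref{lem:slack}}\label{sec:slack}

Write $H-\tilde\kappa(g)=\Theta(g)$, where $\Theta(t)=\lambda_i(2\rho)-\lambda_i(t)-\tilde\kappa(t)$. Almost everywhere on $\cB_i$, we have $\Theta'=-1-\tilde\kappa'\in[-1,0]$. Outside $\cB_i$, we have $\Theta'=-\tilde\kappa'$.

An interval between consecutive knots on which $\tilde\kappa$ is not constant must meet $[2\rho-2\delta,2\rho+2\delta]$. If it also leaves the central band, its length is at least $\eps\rho-2\delta\geq8\delta$, by \eqref{eq:critical} and \eqref{eq:bands}. Since $|\tilde\kappa|\leq2\delta$, this shows that $|\Theta'|\leq1/2$ almost everywhere outside $\cB_i$.

Let $\ell=|g(x)-g(y)|\leq d(x,y)$. The interval between $g(x)$ and $g(y)$ has measure at least $\min\{\ell,b(x)+b(y)\}$ outside $\cB_i$. Therefore
\[
 |\Theta(g(x))-\Theta(g(y))|\leq\ell-\tfrac12\min\{\ell,b(x)+b(y)\}\leq d(x,y)-\tfrac12d'(x,y),
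\]
because the middle expression increases with $\ell$. By \eqref{eq:chi},
\[
 \Lip(8\delta\tilde\chi)\leq8\delta(256L^2+1)/\rho\leq\sigma .
\]
Inserting both estimates in \eqref{eq:F} gives $|F(x)-F(y)|\leq d(x,y)-\frac{1-\sigma}2d'(x,y)$, and $\sigma\leq1/2$.\qed

\subsection{Proof of Lemma~\ref{lem:envelope}}\label{sec:envelope}

We prove $(i)$, and indicate the changes for $(ii)$ at the end. Fix $x$, let $p=d(u,x)$, and evaluate all functions at $x$. We use the bounds
\[
 g\leq5\rho+\delta+p,\qquad b\leq|h|\leq\max(g,2\rho),\qquad |H|\leq5\eps\max(g,2\rho),\qquad |\tilde\chi-\chi|\leq\frac p{48\rho}.
\]
The bound $b\leq|h|$ holds because $2\rho\in\cB_i$, and the last one follows from \eqref{eq:chi}.

\head{Far points}
Suppose that $p>3\rho/2$. Then $U\leq-p/3$ and $\max(g,2\rho)\leq5p$. By \eqref{eq:critical},
\[
 |F|\leq25\eps p+2\delta+8\delta\Big(1+\frac p{48\rho}\Big)\leq26\eps p\leq\frac p6 .
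\]
Hence $F-U\geq p/6\geq b/30\geq\eta b$.

\head{Near points}
From now on $p\leq3\rho/2$. Then $g\leq7\rho$ and $\chi_v=0$. Put $G=H-\kappa(g)$, so that
\[
 F=G+\big[\kappa(g)-\tilde\kappa(g)+8\delta\chi_u\big]-\sigma\big(H-\tilde\kappa(g)\big)+8\delta(\tilde\chi-\chi).
\]
We have $\sigma|H-\tilde\kappa(g)|\leq36\sigma\eps\rho\leq\delta/4$ and $8\delta|\tilde\chi-\chi|\leq\delta/4$. If $x\in Z_u$, the bracket is at least $4\delta$. If $x\notin Z_u$, then $x$ is not exceptional and the bracket is nonnegative. Consequently
\begin{equation}\label{eq:FG}
 F\geq G-\delta/2,\qquad\text{and}\qquad F\geq G+3\delta\quad\text{if }p<\rho+\delta .
\end{equation}

\emph{Case 1: $h\leq a_-$.} If $h\geq-a_+$, then $g$ lies in the central band, so $b=0$ and $G=h-\med(-2\delta,h,2\delta)$. If $h<-a_+$, then the interval between $2\rho$ and $g$ ends with a stretch of length $b$ outside $\cB_i$. So $H\geq h+b$ and $G\geq h+2\delta+b$. In both situations,
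\[
 G\geq\min(0,h+2\delta)+b\qquad\text{and}\qquad G\geq h-2\delta+b .
\]
If $p\geq\rho+\delta$, then \eqref{eq:UV} gives $U\leq\min(0,h+2\delta)-\delta$. If $p<\rho+\delta$, we use $U\leq h+\delta$. Either way, \eqref{eq:FG} yields $F-U\geq b$, which implies both assertions of $(i)$ at $x$.

\emph{Case 2: $h>a_-$ and $p>\rho$.} Here $G\geq a_--2\delta$ and $U<0$. By \eqref{eq:critical}, \eqref{eq:bands} and \eqref{eq:FG},
\[
 F-U\geq a_--5\delta/2\geq\eps\rho/2\geq\eta b,
\]
since $b\leq7\rho$.

\emph{Case 3: $h>a_-$ and $p\leq\rho$.} Now \eqref{eq:FG} gives $F\geq a_-+\delta$, so by \eqref{eq:UV},
\begin{equation}\label{eq:case3}
 U-F\leq h-a_- .
\end{equation}
The right side is the distance from $g$ to the central band. The triangle inequality $p\geq\rho+\delta-g$ also gives $U\leq g$, and so $U-F\leq g-\eps\rho$. By \eqref{eq:bands}, $b\geq\min(h-a_-,\,g-\eps\rho)$. Hence $U-F\leq b$. This proves $(i)$.

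\head{The assertion for $v$}
Exchange $u$ with $v$ and $a_-$ with $a_+$. Replace $U$ by $-V$, and each of $h,H,\kappa,\tilde\kappa,\chi,\tilde\chi,F$ by its negative. The initial bounds remain true because $g(v)\leq5\rho+\delta$. Using the second inequality in \eqref{eq:UV}, the argument is unchanged up to and including \eqref{eq:case3}. In Case~3, $g$ now lies above the central band and is at most $7\rho$. By \eqref{eq:bands}, the central band is the nearest one, so the right side of \eqref{eq:case3} equals $b$. This proves $(ii)$.\qed

\end{document}
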